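# Singular supports of twisted IC sheaves on Quasimaps' spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** Let $G$ be an almost simple simply connected complex group with flag variety $\mathcal B$. Drinfeld's Quasimaps' space $\mathcal Q^D_\alpha$ compactifies the space of maps $\mathbb P^1\to\mathcal B$ of degree $\alpha$. It is stratified by the type of the defect, a divisor whose coefficients are sums of positive coroots. Finkelberg, Kuznetsov and Mirković [FKM] proved that for $G=SL_n$ the IC sheaf of $\mathcal Q^D_\alpha$ has irreducible singular support. Their proof depends on the smallness [Ku] of Laumon's resolution, which is special to type $A$.

The boundary of $\mathcal Q^D_\alpha$ is locally given by one equation. Hence for every field $\mathbb K$ and every $q\in\mathbb K^\times$ there is a *twisted* IC sheaf, with monodromy $q$ in this equation. Such sheaves define metaplectic Eisenstein series [Ly] and the functor from twisted Whittaker sheaves to modules over the small quantum group [GL].

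We compute their characteristic cycles for all $G$, $\mathbb K$ and $q$. For a positive coroot $\theta$, let $\ell_\theta$ be the order of $q^{(\theta,\theta)/2}$, where short coroots have square length 2.

> *The characteristic cycle is reduced. It contains the conormal variety of a stratum if and only if every coefficient of the defect has the form $k\theta$, with $\theta$ a positive coroot and $0<k<\ell_\theta$.*

If $q$ is a root of unity whose order is not too small, these $k\theta$ are exactly the weights of the nonzero powers of root vectors in Lusztig's small quantum group. If $q=1$ there are none, and the singular support is irreducible. As an application we compute all stalks of the twisted IC sheaves, in every characteristic.

**1.2.** In characteristic zero the stalks were found in [Ku], [FFKM], [BFGM] for $q=1$, and by Lysenko [Ly] in the twisted case. Achar, Dhillon and Riche [ADR] treated $q=1$ in good characteristic and left bad characteristic open. Our proofs use neither these computations nor the geometric Satake equivalence.

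The main step shows that the vanishing cycles of a Hamiltonian of the torus action carry the twisted IC sheaf to that of a root subgroup $SL_2$. The Hamiltonian structure comes from [FKMM]. Torus actions were used to compute characteristic cycles on the loop Grassmannian by Evens and Mirković [EM].

In rank one we take vanishing cycles of the Whittaker function. This is a topological form of Gaitsgory's functor [Ga] to the factorizable sheaves of [BFS]. Compare [Ra] for $q=1$, and [NT] for Whittaker functionals as microstalks. The computation in 4.4 adapts to arbitrary fields the method of Kapranov and Schechtman [KS20].

## 2. Reductions of the main theorem

### 2.1. Notations

**2.1.1.** Fix a maximal torus and a Borel subgroup $T\subset B=TN\subset G$. Let $I$ be the set of simple coroots and $R^+$ the set of positive coroots. For $\alpha=\sum a_ii\in\mathbb N[I]$ put $|\alpha|=\sum a_i$. Normalize the invariant form on $\mathfrak g$ as in 1.1, and put $d_\theta=(\theta,\theta)/2$. Then $(\theta,\cdot)=d_\theta\check\theta$ on $\mathfrak t$, where $\check\theta$ is the root corresponding to $\theta$.

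Let $\mathbb A^\gamma$ be the space of colored divisors $\sum\gamma_jx_j$ of degree $\gamma$ on $\mathbb A^1$, that is, of $I$-tuples of monic polynomials. Its strata $\mathbb A^\gamma_\Gamma$ are indexed by the partitions $\Gamma=\{\!\{\gamma_1,\dots,\gamma_r\}\!\}$ of $\gamma$. The stratum with $r=1$ is called the *diagonal*. For one color we write $\mathbb A^{(k)}$.

**2.1.2.** Let $v_i\in V_{\omega_i}$ be highest vectors of the fundamental representations. The zastava space $\mathcal Z_\alpha$ is the reduced variety of tuples of polynomials
$$\varphi_i(z)=z^{a_i}v_i+(\text{lower terms})\in V_{\omega_i}[z],\qquad i\in I,$$
with values in the closure of $G\cdot(v_i)_{i\in I}\cong G/N$. The tuples in which no $\varphi_i$ has a zero form the smooth open subset $j:\mathcal Z^\circ_\alpha\hookrightarrow\mathcal Z_\alpha$ of based maps $(\mathbb P^1,\infty)\to(\mathcal B,B)$. It has dimension $2|\alpha|$. The group $B$ acts by $\varphi_i\mapsto\omega_i(b)^{-1}b\varphi_i$.

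The $v_i$-coordinates $P_i$ of the $\varphi_i$ define a map $\pi:\mathcal Z_\alpha\to\mathbb A^\alpha$. It has the section $s$ given by $\varphi_i=P_iv_i$. A regular antidominant cocharacter of $T$ contracts $\mathcal Z_\alpha$ onto this section.

Multiplication by monic polynomials gives finite maps $\iota:\mathcal Z_\beta\times\mathbb A^{\alpha-\beta}\to\mathcal Z_\alpha$. The strata of $\mathcal Z_\alpha$ are
$$\mathcal S_{\beta,\Gamma}=\iota(\mathcal Z^\circ_\beta\times\mathbb A^{\alpha-\beta}_\Gamma).$$
For $\varphi\in\mathcal Z_\beta^\circ$, the divisor $D$ is the *defect* of $\iota(\varphi,D)$. We identify the closed stratum with the diagonal.

**2.1.3.** We use two known facts.

**(Z1)** [FM, 6.3], [BFGM, §2]. Over the open set of disjoint pairs in $\mathbb A^\beta\times\mathbb A^\gamma$, the pullback of $\mathcal Z_{\beta+\gamma}$ is isomorphic to $\mathcal Z_\beta\times\mathcal Z_\gamma$. The isomorphism preserves defects.

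**(Z2)** [BDF, 1.4 and Theorem 1.6(2),(3)]. The boundary $\mathcal Z_\alpha\setminus\mathcal Z_\alpha^\circ$ is the zero set of a function $F_\alpha$, the *boundary equation*. It is an eigenfunction of $T$: an element $t$ multiplies its values by the character $-(\alpha,\cdot)$ evaluated at $t$. Under (Z1), the ratio $F_{\beta+\gamma}/F_\beta F_\gamma$ is an invertible function of the two disjoint divisors. The last two assertions are read off from the coordinate formulas of *loc. cit.*

For $SL_2$, the space $\mathcal Z_k=\mathbb A^{2k}$ consists of the pairs $(P,Q)$ with $P$ monic of degree $k$ and $\deg Q<k$. The boundary equation is the resultant $\operatorname{Res}(P,Q)$.

**2.1.4.** Sheaves are taken in the classical topology, with coefficients in an arbitrary field $\mathbb K$. All functors are derived. Let $\mathcal L_q$ be the rank one local system on $\mathbb C^\times$ with monodromy $q\in\mathbb K^\times$. On $\mathcal Z^\circ_\alpha$ put $\mathcal M_\alpha=F_\alpha^*\mathcal L_q[2|\alpha|]$, and set
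$$\Delta_\alpha=j_!\mathcal M_\alpha,\qquad\nabla_\alpha=j_*\mathcal M_\alpha,\qquad IC_\alpha=j_{!*}\mathcal M_\alpha .$$
All three are perverse, because $j$ is affine. Let $\ell_\theta\in\{1,2,\dots,\infty\}$ be the order of $q^{d_\theta}$.

**2.1.5.** For an irreducible subvariety $Y$ of a manifold, let $\Lambda_Y$ be the closure of the conormal bundle to its smooth part. We write the characteristic cycle as $CC(\mathcal F)=\sum m_Y(\mathcal F)\Lambda_Y$, with signs such that $m_Y\ge0$ for perverse sheaves. The numbers $m_Y$ depend only on the Euler characteristics of stalks. They are local, independent of the ambient manifold, and multiplicative for external products. The multiplicity of the diagonal is denoted by $m(\mathcal F)$.

The vanishing cycles of a function $g$ are
$$\Phi_g\mathcal F=R\Gamma_{\{\operatorname{Re}g\ge0\}}(\mathcal F)|_{\{g=0\}}.$$
Besides the Thom–Sebastiani isomorphism, we use the following properties.

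**(V1)** [KS90], [Sch]. The functor $\Phi_g$ is exact for the perverse $t$-structure. It commutes with Verdier duality $\mathbb D$ and with proper direct images. If $\mathcal F$ is constructible for a Whitney stratification, then $\Phi_g\mathcal F$ vanishes at every point where $g$ is a submersion on the stratum.

**(V2)** [Ma, Theorem 2.10], see also [MRW, Theorem 3.5]. The additive operator $CC(\mathcal F)\mapsto CC(\Phi_g\mathcal F)$ takes each $\Lambda_Y$ to an effective cycle, possibly zero. It fixes $\Lambda_Y$ if $g|_Y=0$.

### 2.2. Statements

**Main Theorem.** *For every $G$, $\mathbb K$, $q$ and $\alpha$,*
$$CC(IC_\alpha)=\sum\Lambda_{\mathcal S_{\beta,\Gamma}},$$
*where the sum is over the strata such that every part of $\Gamma$ equals $k\theta$ for some $\theta\in R^+$ and $0<k<\ell_\theta$. The cycle $CC(\Delta_\alpha)$ is given by the same formula without the bound $k<\ell_\theta$.*

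Define polynomials $\mathfrak K_\gamma(t)$ by
$$\sum_\gamma\mathfrak K_\gamma(t)e^\gamma=\prod_{\theta\in R^+,\ \ell_\theta<\infty}(1-te^{\ell_\theta\theta})^{-1}.$$

**Theorem (stalks).** *For every $G$, $\mathbb K$, $q$ and every point $x\in\mathcal S_{\beta,\Gamma}$,*
$$\sum_n\dim\mathcal H^{-n}(IC_\alpha)_x\,t^n=t^{2|\beta|}\prod_{\gamma_j\in\Gamma}\mathfrak K_{\gamma_j}(t^2).$$

The two theorems have the following immediate consequences.

**Corollary.** (a) *For $q=1$ the characteristic cycle of $IC_\alpha$ is irreducible. The local Euler obstruction of $\mathcal Z_\alpha$ along $\mathcal S_{\beta,\Gamma}$ is the product of the numbers of Kostant partitions of the parts of $\Gamma$.*

(b) *The sheaf $\Delta_\alpha$ has no repeated composition factors. It is simple if and only if there is no $\theta\in R^+$ with $\ell_\theta<\infty$ and $\ell_\theta\theta\le\alpha$.*

The space $\mathcal Q^D_\alpha$ is covered by open subsets isomorphic to $\mathcal Z_\alpha\times\mathbb A^{\dim\mathcal B}$. Zastava spaces are also local models, in the smooth topology, for Drinfeld's compactification $\overline{\mathrm{Bun}}_B$ on any curve [BFGM, §3]. Both theorems are local, so they apply to these spaces as well.

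*Example.* Let $G=SL_3$ and let $\theta$ be the highest coroot. Then $\mathcal Z_\theta$ is the product of a line and the cone $y_1y_2=wF_\theta$. For $q\ne1$ all five strata occur in $CC(IC_\theta)$. The local index formula at the vertex reads $2-1-1+1-1=0$.

### 2.3. Factorization

Let $x=\iota(\varphi,D)$ with $\varphi\in\mathcal Z_\beta^\circ$ and $D=\sum\gamma_jx_j$. Call $x$ *split* if $\pi(\varphi)$ is disjoint from $D$. For any nonzero $v\in V_{\omega_i}$, the $v_i$-coordinate of $nv$ is nonzero for general $n\in N$. Hence every $N$-orbit contains a split point. The group $N$ preserves the strata. Being unipotent, it also preserves $F_\alpha$.

By (Z1), a neighbourhood of a split point is isomorphic to a neighbourhood in $\mathcal Z_\beta^\circ\times\prod\mathcal Z_{\gamma_j}$ of a point $(\varphi',(s(\gamma_jx_j))_j)$. By (Z2), this isomorphism identifies $IC_\alpha$ with $\mathcal M_\beta\boxtimes(\boxtimes_jIC_{\gamma_j})$. The same holds for $\Delta_\alpha$ and $\nabla_\alpha$.

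Moreover, translations of $z$ make each $\mathcal Z_{\gamma_j}$, with its sheaves, a product along the diagonal. So the stratification is analytically trivial along every stratum, and in particular it is Whitney. Our sheaves are constructible for it, and
$$m_{\mathcal S_{\beta,\Gamma}}(IC_\alpha)=\prod_jm(IC_{\gamma_j}),\qquad m_{\mathcal S_{\beta,\Gamma}}(\Delta_\alpha)=\prod_jm(\Delta_{\gamma_j}).$$
The Main Theorem is therefore equivalent to the next statement.

**Proposition.** *If $\gamma>0$ is not a multiple of a coroot, then $m(\Delta_\gamma)=m(IC_\gamma)=0$. If $\gamma=k\theta$, then $m(\Delta_\gamma)=1$, and $m(IC_\gamma)$ is $1$ for $k<\ell_\theta$ and $0$ for $k\ge\ell_\theta$.*

### 2.4. Two functions

Define a $B$-equivariant map $\xi:\mathcal Z_\beta\to\mathfrak g/\mathfrak n$, for $\beta=\sum b_ii$, by the expansion
$$z^{-b_i}\varphi_i(z)=v_i+z^{-1}\xi(\varphi)v_i+O(z^{-2}).$$
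For $u\in\mathfrak b$ put $f_u=(u,\xi)$. This function is invariant under the centralizer of $u$ in $B$, and
$$f_u\Big(\iota\big(\varphi,\textstyle\sum\gamma_jx_j\big)\Big)=f_u(\varphi)-\sum(u,\gamma_j)x_j.\tag{1}$$
For $u\in\mathfrak t$ it is pulled back by $\pi$ from the function $-\sum(u,\gamma_j)x_j$, which is additive in the divisor.

Fix $\gamma>0$. Choose a cocharacter $h$ of $T$ such that

* $(h,\gamma)=0$;
* $(h,\beta)\ne0$ whenever $\beta$ is not proportional to $\gamma$ and either $\beta\in R^+$ or $0<\beta\le\gamma$.

Put $f=f_h$. It vanishes on the diagonal of $\mathcal Z_\gamma$.

Suppose that $\gamma=k\theta$, and choose an $\mathfrak{sl}_2$-triple $e_\theta,\theta,e_{-\theta}$. Primes will mark objects attached to $SL_2$ and to the parameter $q^{d_\theta}$. The formula
$$\epsilon(P,Q)_i=P^{\langle\omega_i,\theta\rangle}\exp\big((Q/P)e_{-\theta}\big)v_i$$
defines a closed embedding $\epsilon:\mathcal Z'_k\hookrightarrow\mathcal Z_{k\theta}$, which multiplies defects by $\theta$. Put $W=f_{e_\theta}/d_\theta$. Then $f\circ\epsilon=0$, and $W\circ\epsilon$ is the coefficient of $z^{k-1}$ in $Q$. We denote this coefficient by $W$ too.

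### 2.5. Two propositions

**Key Proposition.** *If $\gamma$ is not a multiple of a coroot, then $\Phi_f\Delta_\gamma=\Phi_fIC_\gamma=0$. If $\gamma=k\theta$, then*
$$\Phi_f\Delta_\gamma\cong\epsilon_*\Delta'_k,\qquad\Phi_fIC_\gamma\cong\epsilon_*IC'_k.$$

**Proposition (rank one).** *We have $m(\Phi_W\Delta'_k)=1$. The number $m(\Phi_WIC'_k)$ is $1$ for $k<\ell_\theta$ and $0$ for $k\geq\ell_\theta$.*

These are proved in Sections 3 and 4. Together with the following lemma they imply Proposition 2.3, and hence the Main Theorem.

### 2.6. Comparison of multiplicities

**Lemma.** *Let $\mathcal F$ be a perverse sheaf on $\mathcal Z_\gamma$, constructible for our stratification.*

(a) $m(\mathcal F)\le m(\Phi_f\mathcal F)$.

(b) *If $\gamma=k\theta$, then $m(\mathcal F)=m(\Phi_W\Phi_f\mathcal F)$.*

*Proof.* Part (a) follows from (V2), since $f$ vanishes on the diagonal.

For (b), property (V2) gives numbers $c_Y\ge0$ such that
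$$m(\Phi_W\Phi_f\mathcal G)=\sum_Yc_Y\,m_Y(\mathcal G)$$
for all $\mathcal G$. We must show that $c_S=1$ for the diagonal and $c_S=0$ for every other stratum $S=\mathcal S_{\beta,\Gamma}$.

If $\beta=0$ and all parts of $\Gamma$ are multiples of $\theta$, then $f$ and $W$ vanish on $S$ by (1). Both operators then fix $\Lambda_S$, which gives the required value of $c_S$.

In the remaining cases it suffices to find a perverse sheaf $\mathcal G$ with support $\overline S$ and $\Phi_W\Phi_f\mathcal G=0$. Indeed, then $0\ge c_Sm_S(\mathcal G)$ and $m_S(\mathcal G)>0$. Consider the finite surjection
$$\nu:\mathcal Z_\beta\times\mathbb A^r\to\overline S,\qquad(\varphi,x_1,\dots,x_r)\mapsto\iota\big(\varphi,\textstyle\sum\gamma_jx_j\big).$$
Put $\mathcal G=\nu_*(\mathcal J\boxtimes\mathbb K[r])$, where $\mathcal J$ is the sheaf $IC_\beta$ for $q=1$.

If some $\gamma_j$ is not a multiple of $\theta$, then by (1) the function $f\circ\nu$ has a nonzero linear term in $x_j$. Hence $\Phi_f\mathcal G=0$.

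Otherwise $\beta=k'\theta$ with $k'>0$, and $f\circ\nu$, $W\circ\nu$ depend only on $\varphi$. The same $h$ is an admissible choice for $\beta$. By the Key Proposition, $\Phi_f\mathcal J$ is a shifted constant sheaf on the affine space $\mathcal Z'_{k'}$. Since $W$ is a coordinate on this space, $\Phi_W\Phi_f\mathcal G=0$. $\Box$

## 3. The proof of the Key Proposition

### 3.1. Critical points

The next lemma says that $f_u$ is the Hamiltonian of $u$ for the symplectic form of [FKMM]. We include the short proof.

**Lemma.** *For $u\in\mathfrak b$, the critical scheme of $f_u$ on $\mathcal Z^\circ_\beta$ is the zero scheme of the vector field generated by $u$.*

*Proof.* A map $\varphi\in\mathcal Z_\beta^\circ$ defines subbundles $\mathfrak n_\varphi\subset\mathfrak b_\varphi\subset\mathfrak g\otimes\mathcal O_{\mathbb P^1}$. The bundle $\mathfrak b_\varphi/\mathfrak n_\varphi$ is trivial and $\mathcal O(-\infty)$ is acyclic. So the tangent space at $\varphi$ is
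$$\Theta=H^0\big((\mathfrak g/\mathfrak b_\varphi)(-\infty)\big)=H^0\big((\mathfrak g/\mathfrak n_\varphi)(-\infty)\big).$$
A section $\eta$ in the second group corresponds to the variation $\dot\varphi_i=\eta\varphi_i$. Hence $d\xi(\eta)=\lim_{z\to\infty}z\eta(z)$.

We have $\mathfrak g/\mathfrak n_\varphi=\mathfrak b_\varphi^*$, so Serre duality and the form $dz$ give $\Theta^*=H^1(\mathfrak b_\varphi(-\infty))$. The connecting map $\partial:\Theta\to\Theta^*$ of the sequence
$$0\to\mathfrak b_\varphi(-\infty)\to\mathfrak g\otimes\mathcal O(-\infty)\to(\mathfrak g/\mathfrak b_\varphi)(-\infty)\to0$$
is bijective, because the middle term is acyclic. As $\varphi$ varies, $\partial$ is an isomorphism between the tangent and cotangent bundles.

The vector field of $u$ is the class of the constant section $u$ in $\mathfrak g/\mathfrak b_\varphi$. Choose a section $\tilde u$ of $\mathfrak b_\varphi$ near $\infty$ with $\tilde u(\infty)=u$. Up to sign, $\partial u$ is represented by the Čech cocycle $\tilde u$ on a punctured neighbourhood of $\infty$. Its pairing with $\eta$ is
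$$\operatorname{res}_\infty(\tilde u,\eta)\,dz=-(u,d\xi(\eta)).$$
Thus $\partial u=\pm df_u$. $\Box$

### 3.2. The open stratum

By the lemma, the critical scheme of $f$ on $\mathcal Z_\beta^\circ$ is the fixed scheme of the cocharacter $h$. It is smooth, so $f$ is a Morse–Bott function.

A fixed based map lands in the component of $\mathcal B^h$ through $B$, which is the flag variety of the centralizer of $h$. By the choice of $h$, this component is a point unless $\gamma$ is a multiple of a coroot $\theta$. In that case it is the projective line of the root subgroup $SL_2$ attached to $\theta$.

So for $\beta>0$ the critical locus is empty, unless $\gamma=k\theta$ and $\beta=k'\theta$. In that case it equals $\epsilon(\mathcal Z'^\circ_{k'})$. In particular $\Phi_f\mathcal M_\gamma=0$ if $\gamma$ is not a multiple of a coroot.

Let $\gamma=k\theta$. By the Morse–Bott lemma, $\Phi_f\mathcal M_\gamma$ is the restriction of $\mathcal M_\gamma$ to the critical locus, shifted to be perverse and twisted by an orientation local system. The latter belongs to a maximal real subbundle of the normal bundle on which the real part of the Hessian is negative definite.

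The normal bundle is the sum $\mathcal N^+\oplus\mathcal N^-$ of its positive and negative weight parts. The Hessian is $h$-invariant, so both parts are isotropic, of half rank. The real subbundle therefore projects isomorphically onto the complex bundle $\mathcal N^+$, and is oriented.

The function $F_\gamma\circ\epsilon$ is invertible off the irreducible hypersurface $\operatorname{Res}=0$ in an affine space. Hence it is a constant times a power of $\operatorname{Res}$. The $T$-weights of $F_\gamma$ and $\operatorname{Res}$ are $-kd_\theta\check\theta$ and $-k\check\theta$, so the exponent is $d_\theta$. We conclude that
$$\Phi_f\mathcal M_\gamma\cong\epsilon_*\mathcal M'_k.\tag{2}$$

### 3.3. Contraction

Let $Y$ be a variety and $V$ a vector space with a $\mathbb C^\times$-action of positive weights. Let $p:Y\times V\to Y$ be the projection and $s$ the zero section. A complex $\mathcal F$ on $Y\times V$ is *conic* if its cohomology sheaves are locally constant on the orbits of $\mathbb R_{>0}$. For such a complex, $p_*\mathcal F\cong s^*\mathcal F$ [KS90, §3.7].

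Let $g$ be a function on $Y$. The complex $R\Gamma_{\{\operatorname{Re}g\circ p\ge0\}}\mathcal F$ is again conic, and $p_*$ commutes with local cohomology. Therefore
$$s^*\Phi_{g\circ p}\mathcal F\cong\Phi_g\,s^*\mathcal F.\tag{3}$$
This applies to our sheaves on $\mathcal Z_\alpha$, which by 2.1.2 is a closed conic subvariety of such a product with $Y=\mathbb A^\alpha$.

### 3.4. The boundary

**Lemma.** *The stalk of $\Phi_f\Delta_\gamma$ vanishes at every boundary point.*

*Proof.* Let $x=\iota(\varphi,D)$ with $\varphi\in\mathcal Z_\beta^\circ$, $D\neq0$ and $f(x)=0$. If $\varphi$ is not critical for $f$ on $\mathcal Z^\circ_\beta$, then the stalk vanishes by (1) and (V1).

Suppose that $\varphi$ is critical. If $\beta=0$, then $x$ is split. Otherwise $\varphi=\epsilon(P,Q)$ with $P$ and $Q$ coprime, by 3.2. The element $\exp(ce_\theta)\in N$ centralizes $h$, so it preserves both $f$ and $\Delta_\gamma$. It replaces $P$ by $P+cQ$, which for general $c$ has no root in the support of $D$. So in either case we may assume that $x$ is split.

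By (Z1) and (Z2) we may now replace $\mathcal Z_\gamma$, $\Delta_\gamma$ and $x$ by
$$\mathcal Z_\beta^\circ\times\mathcal Z_{\gamma-\beta},\qquad\mathcal M_\beta\boxtimes\Delta_{\gamma-\beta},\qquad(\varphi',s(D)).$$
Since $f$ is an additive function of the divisor $\pi$, it becomes the pullback of a function on $Y=\mathcal Z_\beta^\circ\times\mathbb A^{\gamma-\beta}$. The zero section of $\mathcal Z_{\gamma-\beta}$ lies in the boundary, so $s^*\Delta_{\gamma-\beta}=0$. The lemma follows from (3). $\Box$

### 3.5. End of the proof

By 3.2 and 3.4, the sheaf $\Phi_f\Delta_\gamma$ is zero in the first case of the Key Proposition and is $\epsilon_*\Delta'_k$ in the second. Apply this to $q^{-1}$ and dualize. We find that $\Phi_f\nabla_\gamma$ is zero or $\epsilon_*\nabla'_k$, respectively.

By exactness, $\Phi_fIC_\gamma$ is the image of the morphism $\Phi_f\Delta_\gamma\to\Phi_f\nabla_\gamma$. This morphism is an isomorphism over $\mathcal Z^\circ_\gamma$. Hence its image is zero or $\epsilon_*IC'_k$, respectively. $\Box$

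## 4. Rank one

In this section $G=SL_2$. We drop the primes and write $\ell$ for the order of $q$. The fiber of the vector bundle $\pi:\mathcal Z_k\to\mathbb A^{(k)}$ over $P$ is denoted by $V_P$.

### 4.1. Vanishing cycles as fiberwise cohomology

**Lemma.** *Let $\mathcal F$ be constructible for the stratification of $\mathcal Z_k$. Then $\Phi_W\mathcal F$ is supported on the zero section, and*
$$(\Phi_W\mathcal F)_P\cong R\Gamma_c\big(V_P\cap\{\operatorname{Re}W\ge0\},\mathcal F\big).$$

*Proof.* By (1), the function $W$ is a submersion on every stratum outside the zero section. This gives the first assertion. It also gives
$$\Phi_W\mathbb D\mathcal F\cong s^*R\Gamma_{\{\operatorname{Re}W\ge0\}}\mathbb D\mathcal F\cong\pi_*R\Gamma_{\{\operatorname{Re}W\ge0\}}\mathbb D\mathcal F,$$
where the second isomorphism is contraction. Now dualize and use base change for $\pi_!$. $\Box$

A closed half-plane has no cohomology with compact supports. Hence a locally closed subset of $V_P$ contributes nothing to the formula if it lies in one stratum and is stable under translations along a line on which $W$ is nonconstant.

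### 4.2. Passing to configurations

Let $j_U:U\hookrightarrow\mathbb A^{(k)}$ be the complement of the discriminant. On $U$ put $\mathcal E=\operatorname{Disc}^*\mathcal L_q\otimes\operatorname{sgn}$. This rank one local system has monodromy $-q$ along a half-twist. Set
$$\mathcal D_k=j_{U!}\mathcal E[k],\qquad\mathcal P_k=j_{U!*}\mathcal E[k].$$

**Lemma.** *We have $\Phi_W\Delta_k\cong\mathcal D_k$. If $q\ne1$, then $\Phi_WIC_k\cong\mathcal P_k$. If $q=1$, then $\Phi_WIC_k=0$.*

*Proof.* Suppose that $P$ has a multiple root $w$. The polynomial $P/(z-w)$ vanishes at all roots of $P$. So the translation $Q\mapsto Q+cP/(z-w)$ preserves $V_P\cap\mathcal Z_k^\circ$, and it adds $c$ to $W$. By 4.1, $(\Phi_W\Delta_k)_P=0$.

Over $U$, write $Q/P=\sum b_r/(z-w_r)$. Then
$$W=\sum b_r,\qquad\operatorname{Res}(P,Q)=\pm\operatorname{Disc}(P)\prod b_r.$$
In one variable $b$, the vanishing cycles of the extension by zero of $\mathcal L_q$ form a line in degree 1. By the Thom–Sebastiani isomorphism, $\Phi_W\Delta_k|_U$ is the tensor product of $\operatorname{Disc}^*\mathcal L_q[2k]$ with $k$ such lines. These lines have odd degree, so permutations of the roots act on their product by the sign. This proves the first assertion.

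By duality, $\Phi_W\nabla_k$ is the $*$-extension of its restriction to $U$. For $q\ne1$ the above coordinates show that $\Delta_k\to\nabla_k$ is an isomorphism over $U$. The second assertion follows by exactness.

For $q=1$ the sheaf $IC_k$ is constant on $\mathbb A^{2k}$, and $W$ is a coordinate. $\Box$

### 4.3. The real locus

Let $\mathbb R^{(k)}\subset\mathbb A^{(k)}$ be the set of divisors supported on $\mathbb R$. It is a union of open cells indexed by the compositions of $k$. A cell of real dimension $r$ lies in a stratum of complex dimension $r$. For a complex $\mathcal F$ constructible for the stratification of $\mathbb A^{(k)}$, put
$$\mathsf H(\mathcal F)=R\Gamma_c(\mathbb R^{(k)},\mathcal F).$$

**Lemma.** $m(\mathcal F)=\chi(\mathsf H(\mathcal F))$.

*Proof.* Both sides are linear in the constructible function $\chi(\mathcal F)$. It is therefore enough to consider $\mathcal F=\nu_*\mathbb K[r]$, where $\nu:\mathbb A^r\to\mathbb A^{(k)}$ is a map $(x_j)\mapsto\sum k_jx_j$ with all $k_j>0$. The right side is 1, because $\nu^{-1}(\mathbb R^{(k)})=\mathbb R^r$.

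Let $p_n$ be the power sums, and put $g=p_2+\sum_{n=3}^kc_np_n$ with general $c_n$. The restriction of $g$ to the diagonal has a Morse point at the origin, and $dg(0)$ is a general conormal covector. Hence $m(\mathcal F)=\dim(\Phi_g\mathcal F)_0$. The function $g\circ\nu=\sum k_jx_j^2+\cdots$ has a nondegenerate critical point at $0$, so this dimension is 1. $\Box$

Only the open cell contributes to $\mathsf H(\mathcal D_k)$. Hence $\mathsf H(\mathcal D_k)=\mathbb K$, in degree 0.

### 4.4. The intermediate extension

**Proposition.** *Let $q\ne1$.*

(a) *The map $\mathsf H(\mathcal D_k)\to\mathsf H(\mathcal P_k)$ is an isomorphism for $k<\ell$. For $k\ge\ell$ we have $\mathsf H(\mathcal P_k)=0$.*

(b) *If $k=n\ell$, then the stalk of $\mathcal P_k$ at the origin is $\mathbb K[2n]$.*

*Proof.* For a composition $c=(k_1,\dots,k_r)$ of $k$, let $X_c\subset\mathbb A^{(k)}$ consist of the divisors lying on $r$ horizontal lines, with degrees $k_1,\dots,k_r$ in the order of height. Thus $X_c\cong\mathbb R^r\times\prod\mathbb R^{(k_j)}$.

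Let $\mathcal F_k$ be $\mathcal D_k$ or $\mathcal P_k$. Near $X_c$ it is the external product of the $\mathcal F_{k_j}$. Filtering by $r$ gives a spectral sequence converging to $H_c^*(\mathbb A^{(k)},\mathcal F_k)$, whose first page is the cohomology of
$$\bigoplus_c\mathsf H(\mathcal F_{k_1})\otimes\dots\otimes\mathsf H(\mathcal F_{k_r})[-r].\tag{4}$$
It is compatible with the map $\mathcal D_k\to\mathcal P_k$.

For $\mathcal D_k$ each summand of (4) is a line in degree $r$, and we obtain the Fox–Neuwirth cellular complex (see [ETW, §4]). Its incidence coefficients come from merging two adjacent lines, carrying $a$ and $b$ points, in all possible shuffles. A shuffle with $i$ inversions contributes $(-1)^i$ from the orientations and $(-q)^i$ from the monodromy. Here we replace $q$ by $q^{-1}$ if the conventions require it, which does not change $\ell$.

Summing over shuffles gives the Gaussian binomial coefficient $\binom{a+b}{a}_q$. So the complex is dual to the weight $k$ part of the reduced bar complex of the algebra with basis $y^{(a)}$, $a\geq 0$, and product
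$$y^{(a)}y^{(b)}=\binom{a+b}{a}_qy^{(a+b)}.$$

We prove (a) by induction, the case $k=1$ being clear. Let $k\ge2$. On a cell of $\mathbb R^{(k)}$ of dimension $r<k$, the stalks of $\mathcal P_k$ lie in degrees $<-r$. Hence $\mathsf H(\mathcal P_k)$ has no cohomology in positive degrees, and $\mathsf H^0(\mathcal D_k)\to\mathsf H^0(\mathcal P_k)$ is surjective.

On the other hand, $H^*_c(\mathbb A^{(k)},\mathcal P_k)$ is the costalk at the origin, by contraction. By the costalk condition for an intermediate extension along the diagonal, it lies in degrees $\ge2$. By induction, the summands of (4) with $r\ge2$ are concentrated in degree $r$. Therefore $\mathsf H(\mathcal P_k)$ has no cohomology in negative degrees, and the differential embeds $\mathsf H^0(\mathcal P_k)$ into the sum of the terms with $r=2$.

It follows that $\mathsf H(\mathcal P_k)$ is the image of the map
$$\mathbb K\longrightarrow\bigoplus_{a+b=k,\ 0<a,b<\ell}\mathbb K\qquad\text{with components }\binom ka_q .$$
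These components are nonzero if $k<\ell$, and all vanish if $k\ge\ell$. This proves (a).

By (a), the complex (4) for $\mathcal P_k$ is the quotient of the one for $\mathcal D_k$ by the summands in which some $k_j\ge\ell$. It is dual to the weight $k$ part of the bar complex of the subalgebra spanned by the $y^{(a)}$ with $a<\ell$. This subalgebra is $A=\mathbb K[y]/(y^\ell)$. Hence
$$\mathcal H^{-i}(\mathbb D\mathcal P_k)_0\cong H^i_c(\mathbb A^{(k)},\mathcal P_k)^*\cong\operatorname{Tor}^A_i(\mathbb K,\mathbb K)_k .$$
The minimal resolution of $\mathbb K$ has differentials $y,y^{\ell-1},y,\dots$. So $\operatorname{Tor}_{2n}$ is a line of weight $n\ell$, and $\operatorname{Tor}_{2n+1}$ is a line of weight $n\ell+1$. Since $\mathbb D\mathcal P_k$ is the sheaf $\mathcal P_k$ for $q^{-1}$, this proves (b). $\Box$

The rank one Proposition of 2.5 follows from 4.2, 4.3 and 4.4(a). The proof of the Main Theorem is complete. $\Box$

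## 5. Stalks

Put $\mathcal A_\gamma=s^*IC_\gamma$, a complex on $\mathbb A^\gamma$. By 2.3, the theorem on stalks is equivalent to the statement that the stalk of $\mathcal A_\gamma$ at the origin has Poincaré polynomial $\mathfrak K_\gamma(t^2)$.

### 5.1. Rank one

**Lemma.** *Let $G=SL_2$ and $k>0$. Then $\mathcal A_k=0$ unless $k=n\ell$ for an integer $n$. In that case $\mathcal A_k$ is the constant sheaf $\mathbb K[2n]$ on $\mathbb A^{(n)}$, embedded into $\mathbb A^{(k)}$ by $D\mapsto\ell D$.*

*Proof.* For $q=1$ this is clear, so let $q\ne1$. The pullback of $IC_k$ under the action of $\mathbb C^\times$ scaling $Q$ is $\mathcal L_{q^k}\boxtimes IC_k$. This action fixes the zero section, so $\mathcal A_k=0$ unless $q^k=1$.

Let $k=n\ell$. Apply Lemma 4.1 with $P=z^k$, and decompose $V_P$ by the order $i$ of vanishing of $Q$ at $0$.

* A piece with $i\le k-2$ lies in one stratum and is stable under adding $cz^{k-1}$. It contributes nothing.
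* On the piece with $i=k-1$ the sheaf $IC_k$ vanishes by factorization, since $\ell\nmid k-1$.

Only the point $Q=0$ remains. Hence $(\mathcal A_k)_0\cong(\mathcal P_k)_0\cong\mathbb K[2n]$, by 4.2 and 4.4(b). By factorization, $\mathcal A_k=\mathcal C[2n]$, where $\mathcal C$ is a constructible sheaf on $\mathbb A^{(n)}$ all of whose stalks are one-dimensional. We must show that $\mathcal C$ is constant.

Since $\mathcal A_k=\pi_*IC_k$, its costalk at any $P$ is dual to $R\Gamma_c(V_P,\mathbb DIC_k)$. The subset of $V_P$ where $\gcd(P,Q)$ has degree $k-k'$ has dimension $k'$. On it the stalks of $\mathbb DIC_k$ lie in degrees $\le-2k'$. So $R\Gamma_c(V_P,\mathbb DIC_k)$ lies in degrees $\le0$, and the costalks of $\mathcal C$ at points lie in degrees $\ge2n$.

A nonzero subsheaf of $\mathcal C$ with support of dimension $d<n$ would give a nonzero costalk in degree $2d$. Hence $\mathcal C$ embeds into the underived direct image of its restriction to the open stratum. The stalk at the origin then provides a nonzero section of this rank one local system, which is therefore constant. Thus $\mathcal C\subset\mathbb K_{\mathbb A^{(n)}}$. Equality follows by comparing stalks. $\Box$

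### 5.2. Characteristic cycles of the perverse cohomology

Return to arbitrary $G$. Put $\mathcal A^n_\gamma={}^pH^{-n}(\mathcal A_\gamma)$ and $R_q^+=\{\ell_\theta\theta:\theta\in R^+,\ \ell_\theta<\infty\}$.

By (3) and the Key Proposition, the complex $\Phi_f\mathcal A_\gamma\cong s^*\Phi_fIC_\gamma$ is $\mathcal A'_k$ if $\gamma=k\theta$, and is zero if $\gamma$ is not a multiple of a coroot. The functor $\Phi_f$ is exact, and $W$ vanishes on the zero section. So Lemmas 2.6 and 5.1 give
$$m(\mathcal A_\gamma^n)=\begin{cases}1&\text{if }n=1\text{ and }\gamma\in R^+_q,\\0&\text{otherwise.}\end{cases}$$

Near a divisor $\sum\gamma_jx_j$, the complex $\mathcal A_\gamma$ is the external product of the $\mathcal A_{\gamma_j}$. By the Künneth formula for perverse cohomology,
$$CC(\mathcal A^n_\gamma)=\sum_\kappa\Lambda_{\mathbb A^\gamma_\kappa},\tag{5}$$
where $\kappa$ runs over the partitions of $\gamma$ into exactly $n$ elements of $R_q^+$.

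### 5.3. End of the proof

All the strata in (5) have dimension $n$. Hence $\mathcal A_\gamma^n$ has exactly one composition factor for each $\kappa$. This factor is the intermediate extension of a rank one local system $\mathcal E_\kappa$ on $\mathbb A^\gamma_\kappa$, and its characteristic cycle is irreducible.

Suppose that $\ell_\theta\theta$ occurs $n_\theta$ times in $\kappa$. Let
$$\nu_\kappa:\mathbb A^\kappa=\prod_\theta\mathbb A^{(n_\theta)}\to\mathbb A^\gamma,\qquad(D_\theta)\mapsto\sum\ell_\theta\theta\cdot D_\theta.$$
This map is finite, and it identifies the open set of distinct points with $\mathbb A^\gamma_\kappa$. So our composition factor is $\nu_{\kappa*}IC(\mathbb A^\kappa,\mathcal E_\kappa)$.

If $\mathcal E_\kappa$ had nontrivial monodromy around a divisor in $\mathbb A^\kappa$, then the conormal variety of that divisor would occur in the characteristic cycle of $IC(\mathbb A^\kappa,\mathcal E_\kappa)$. The direct image under $\nu_\kappa$ is locally a direct sum of perverse sheaves indexed by the points of the fiber. So its characteristic cycle would contain the conormal variety of the image of the divisor, which has dimension $n-1$. This contradicts (5).

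Therefore $\mathcal E_\kappa$ extends to the affine space $\mathbb A^\kappa$ and is constant. The composition factor is $\nu_{\kappa*}\mathbb K[n]$. Its stalk at the origin is a line in degree $-n$.

Thus the stalk of $\mathcal A^n_\gamma[n]$ at the origin is concentrated in degree $-2n$. Its dimension is the coefficient of $t^n$ in $\mathfrak K_\gamma(t)$. All these degrees are even, so the spectral sequence of the perverse filtration of $\mathcal A_\gamma$ degenerates on this stalk. This proves the theorem on stalks. $\Box$
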